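\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bu}{\bar u}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}[2]{\|#1\|_{[#2]}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Brinkman's law for a random bed of spheres]{On Brinkman's law and the permeability of a random bed of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Stokes equations in $\R^3$ outside a random array of fixed spheres of radius $a$, whose volume fraction $\phi$ is small but need not tend to zero. We prove that the mean flow obeys Brinkman's equation with relative error $O(\phi)$, uniformly over all length scales, and that the inverse permeability is
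\[
\frac{9\phi}{2a^2}\Big(1+\frac3{\sqrt2}\phi^{1/2}+\frac{135}{64}\phi\log\phi+c\,\phi+o(\phi)\Big).
\]
The square root was predicted by Brinkman in 1947 and the logarithm by Childress in 1972. We identify $c$ and the whole correction of order $\phi$ to the equation. This correction contains Einstein's viscosity and a nonlocal term, so that no choice of coefficients makes Brinkman's equation more accurate.
\end{abstract}
\maketitle

\section{Introduction}

Let $a>0$ and let $\mathcal X$ be a locally finite subset of $\R^3$. Given a force $f\in C_c^\infty(\R^3)^3$, we consider the Stokes problem
\begin{equation}\label{stokes}
\left\{\begin{aligned}-\Delta u+\nabla p&=f,\\ \operatorname{div}u&=0,\end{aligned}\right.
\qquad\text{in }\R^3\setminus\bigcup_{x\in\mathcal X}\overline{B(x,a)},
\end{equation}
with $u=0$ on the holes and at infinity. Precisely, let $V$ be the space of divergence-free fields in $H^1(\R^3)$ that vanish on the holes. Then $u$ is the unique element of the completion of $V$ for the norm $\|\nabla\cdot\|_{L^2}$ such that $\int\nabla u:\nabla\psi=\int f\cdot\psi$ for all $\psi\in V$. We ask which equation governs the mean flow $\E u$ when $\mathcal X$ is random and the holes occupy a small positive fraction $\phi$ of space.

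Brinkman \cite{Br} proposed to replace the holes by a friction term $\alpha^2u$, and he computed $\alpha$ self-consistently. His answer differs from the sum of the individual Stokes drags by a relative amount of order $\phi^{1/2}$. This reflects the screening of interactions beyond the distance $1/\alpha\sim a\phi^{-1/2}$. By formal resummations, Childress \cite{Ch}, Howells \cite{Ho} and Hinch \cite{Hin} confirmed this term and found further terms in $\phi\log\phi$ and $\phi$; see also \cite{KR}. The form of the expansion is specific to random beds: for a lattice the first correction is of order $\phi^{1/3}$ \cite{Ha}.

Rigorous derivations of Brinkman's equation deal with $N$ holes of radius of order $1/N$ in a region of size one. Allaire \cite{Al} treated periodic arrays, and Desvillettes, Golse and Ricci \cite{DGR} allowed moving holes at mutual distance of order $N^{-1/3}$. With random arrays in view, Hillairet \cite{Hil} weakened this separation by means of a non-concentration condition. Random holes are treated in \cite{Ru,CH,GH}, and H\"ofer and Jansen \cite{HJ} obtain rates and fluctuations. In this regime $\phi\sim N^{-2}$ and the sample measures a bounded number of screening lengths. Giunti \cite{Gi} reaches Darcy's law for larger random holes, with $\phi$ still vanishing like a power of $N$. All these results identify the leading friction coefficient. At fixed $\phi$, Darcy's law is known with an abstract permeability \cite{BK}, for which there are variational bounds \cite{RT}. The dilute expansions for two related problems have been established, namely the effective viscosity \cite{GVH,DG1} and, recently, the settling speed \cite{DG2}. For a fixed bed the expansion is not in integer powers of $\phi$, and to our knowledge even Brinkman's term $\phi^{1/2}$ had not been proved.

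\medskip

We now describe the random holes. Let $\Pi$ be a Poisson process of intensity $n$ in $\R^3$, whose points carry independent marks uniformly distributed in $[0,1]$. Two points \emph{overlap} if their distance is less than $2a$. They form a \emph{dimer} if they overlap each other and no third point. We fix $\sigma\in\{0,1,2\}$ and assume:
\begin{itemize}
\item[(A0)] $\mathcal X\subset\Pi$ is a measurable function of $\Pi$ that commutes with translations;
\item[(A1)] a point that overlaps no other point belongs to $\mathcal X$;
\item[(A2)] $\mathcal X$ contains both points of each dimer if $\sigma=2$, only the one with the smaller mark if $\sigma=1$, and neither if $\sigma=0$.
\end{itemize}
Nothing is required of larger overlapping groups. This covers independent spheres ($\mathcal X=\Pi$, $\sigma=2$). It also covers standard models of disjoint spheres: Mat\'ern's first process ($\sigma=0$), and Mat\'ern's second process and random sequential adsorption ($\sigma=1$). There is no minimal gap between holes and no bound on the size of voids. We define $\phi$ as $\frac{4\pi}3a^3$ times the intensity of $\mathcal X$.

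Set
\begin{align}
\alpha^2&=\frac{9\phi}{2a^2}\Big(1+\frac3{\sqrt2}\phi^{1/2}+\frac{135}{64}\phi\log\phi+c_\sigma\phi\Big),\label{alpha}\\
\cS(\xi)&=\big(1+\phi\,\beta(a|\xi|)\big)|\xi|^2+\big(1+\phi\,\eta(|\xi|/\alpha)\big)\alpha^2.\label{symbol}
\end{align}
The constants $c_0=c_1$ and $c_2$ are given by the two-sphere formula \eqref{const}. The continuous functions $\beta$ and $\eta$ are universal and are defined in \eqref{beta} and \eqref{eta}. The function $\beta$ is bounded, and
\[
\beta(0)=\tfrac52,\qquad \eta(0)=0,\qquad \eta(s)=\tfrac{135}{32}\log s+O(1)\ \text{ as }s\to\infty .
\]
We write $\|v\|_\alpha^2=\int|\nabla v|^2+\alpha^2|v|^2$.

\begin{theorem}\label{main}
There are absolute constants $\varepsilon_0,C>0$ with the following property. Assume {\rm(A0)--(A2)} and $na^3\le\varepsilon_0$. For $f\in C_c^\infty(\R^3)^3$, let $u$ solve \eqref{stokes} and let $u_*\in H^1(\R^3)$ solve
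\[
\cS(D)u_*+\nabla p_*=f,\qquad\operatorname{div}u_*=0\qquad\text{in }\R^3 .
\]
Then
\[
\|\E u-u_*\|_\alpha\le C\phi^{17/16}\|u_*\|_\alpha,\qquad
\alpha\,\big\|\,\E|u-u_*|\,\big\|_{L^2}\le C\phi^{1/4}\|u_*\|_\alpha .
\]
\end{theorem}

The constant does not depend on $f$, so the estimates hold at all length scales at once. Let $u_{\mu,\nu}$ solve $-\mu\Delta u+\nu u+\nabla p=f$, $\operatorname{div}u=0$ in $\R^3$, and let $f^{\rm sol}$ be the solenoidal part of $f$.

\begin{corollary}\label{cor}
Under the same assumptions, with $\varepsilon_0$ small enough:
\begin{itemize}
\item[i)] {\rm(Brinkman's law)} $\|\E u-u_{1,\alpha^2}\|_\alpha\le C\phi\|u_{1,\alpha^2}\|_\alpha$.
\item[ii)] {\rm(Darcy's law)} If $a\to0$ with $\phi$ and $f$ fixed, then
\[
\limsup\|\alpha^2\E u-f^{\rm sol}\|_{L^2}\le C\phi^{17/16}\|f^{\rm sol}\|_{L^2}.
\]
\item[iii)] {\rm(Optimality)} For all $\mu,\nu>0$ there is $f$ with $\|\E u-u_{\mu,\nu}\|_\alpha>C^{-1}\phi\|u_*\|_\alpha$.
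\end{itemize}
\end{corollary}

Item ii) says that the permeability of the bed is $\alpha^{-2}(1+O(\phi^{17/16}))$. It applies to every cluster point of $a^{-2}\E u$; we neither prove nor need that there is only one. We comment on the numerical value of $c_0$ in Section \ref{sec_rem}. The exponent $17/16$ has not been optimized. Bounded containers and the equilibrium hard-sphere gas are not treated.

\subsection{Outline of the proof}
Following Brinkman, we expand around the screened operator $-\Delta+\kappa^2$, with $\kappa$ chosen self-consistently. Let $Q_x$ be the reflection by a hole at $x$ for this operator. It is an orthogonal projection, as in \cite{HV}. We build an approximate solution from Wiener--It\^o integrals of products of at most three reflections, and we correct it for close pairs. Expansions without repeated indices are used in the critical regime in \cite{FOT,Ru,HJ}, and truncated chaos expansions are combined with variational formulas in \cite{LQSY}. The variational principle squares the error. It leaves one renormalized two-sphere integral, of the kind found formally in \cite{Ch,Ho,Hin}.

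The difficulty is stability in infinite volume. Voids are arbitrarily large, so the Stokes operator of the bed has no spectral gap. We observe that adding a hole at $x$ forces a field to vanish near $x$. This controls each chaos of the field by the gradient of the next one. The resulting averaged Poincar\'e inequality (Lemma \ref{poincare}) has the screening length as its constant, and it replaces the missing gap.

\subsection{Notations}
By scaling we take $a=1$, except in Section \ref{sec_rem}. We set $B_x=B(x,1)$ and
\[
\|v\|_2=\|v\|_{L^2(\R^3)},\qquad\loc vx=\|v\|_{H^1(B(x,8))}.
\]
The letters $x,y$ denote marked centers, and integrals in these variables include the marks. The Fourier transform is unitary. The symbols $\lesssim$ and $O(\cdot)$ involve absolute constants.

\subsection{Outline of the paper}
Section \ref{sec_det} studies one and two holes. Theorem \ref{main} is proved in Sections \ref{sec_plan}--\ref{sec_asy} and Corollary \ref{cor} in Section \ref{sec_rem}. Two appendices contain a lifting lemma and the facts on Poisson processes that we use.

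\section{Analysis of the Stokes--Brinkman problem}\label{sec_det}

For $0<\kappa\le1$, let $\cH$ be the space of divergence-free fields in $H^1(\R^3)$, with
\[
\ip vw=\int\nabla v:\nabla w+\kappa^2v\cdot w,\qquad\|v\|^2=\ip vv .
\]
For $\kappa=0$ we take the completion in $L^6$. Sobolev's inequality gives $\loc vx\lesssim\|\nabla v\|_2$. The fundamental solution is
\[
G_\kappa(z)=\frac{2\gamma(s)\,\hat z\otimes\hat z+(e^{-s}-\gamma(s))({\rm Id}-\hat z\otimes\hat z)}{4\pi|z|},\qquad
\gamma(s)=\frac{1-(1+s)e^{-s}}{s^2},
\]
where $s=\kappa|z|$, $\hat z=z/|z|$ and $\gamma(0)=1/2$. For $|z|\ge1$ we have $|\nabla^jG_\kappa(z)|\le C_j|z|^{-j}\theta(z)$, where $\theta(z)=(1+|z|)^{-1}(1+\kappa|z|)^{-2}$. For $0<\kappa\le1$,
\begin{equation}\label{theta}
\int\theta^2\lesssim\kappa^{-1},\qquad\int\theta^3\lesssim1+|\log\kappa|,\qquad\int_{|z|>R}\theta^4\lesssim\frac1{1+R}.
\end{equation}

\subsection{Reflections}
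Let $S$ be a set of at most two centers, and let $v$ be divergence-free and $H^1$ on $\bigcup_{x\in S}B(x,8)$. We denote by $Q_Sv$ the element of $\cH$ of least norm that equals $v$ on $\bigcup_{x\in S}B_x$. We abbreviate $Q_x$ and $Q_{xy}$, and $Q_\emptyset=0$. On $\cH$, $Q_S$ is the orthogonal projection whose kernel consists of the fields vanishing on these balls. If $F$ is in the range of $Q_S$, then $\ip Fv$ means $\ip F{Q_Sv}$.

\begin{lemma}\label{refl}
The following hold uniformly in $\kappa\in[0,1]$.
\begin{itemize}
\item[i)] $\|Q_xv\|\lesssim\loc vx$. Moreover $\|Q_{xy}v\|\lesssim\loc vx$ if $|x-y|<4$, and $\|Q_{xy}v\|\lesssim\|Q_xv\|+\|Q_yv\|$ otherwise.
\item[ii)] If $F$ is in the range of $Q_S$, then $\loc Fy\lesssim\sum_{x\in S}\theta(x-y)\|F\|$. Hence $\kappa\|F\|_{H^1}^2\lesssim\|F\|^2$.
\item[iii)] Let $E_\kappa=\|Q_S^\kappa v\|^2$, where the superscript records $\kappa$. Then
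\[
\|\nabla(Q^\kappa_Sv-Q^0_Sv)\|_2^2\le E_\kappa-E_0\lesssim\kappa\sum_{x\in S}\loc vx^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For i), use the competitors $\mathcal L_{\{x\}}v$, $\mathcal L_{\{x,y\}}v$ and $\mathcal L_{\{x\}}Q_xv+\mathcal L_{\{y\}}Q_yv$ given by Lemma \ref{lift}.

For ii), we have $\int F\cdot g=\ip F{Q_S(G_\kappa*g)}$ for $g\in C_c^\infty$. Therefore
\begin{equation}\label{repr}
F(z)\cdot e=\big\langle F,Q_S\big(G_\kappa(z-\cdot)e\big)\big\rangle\qquad\text{if }\operatorname{dist}(z,S)>10,\ e\in\R^3 .
\end{equation}
This formula and its derivatives give the bound when $\operatorname{dist}(y,S)\ge20$. Otherwise Sobolev's inequality suffices. The $H^1$ bound follows by integrating in $y$.

The first inequality in iii) follows from Pythagoras' theorem for $\kappa=0$. Using $Q_S^{\kappa/2}v$ as a competitor and applying ii), we get $E_\kappa-E_{\kappa/2}\lesssim\kappa\sum_x\loc vx^2$. Also $E_\kappa\to E_0$ as $\kappa\to0$, since $Q^0_Sv$ can be truncated at large distance with a Bogovskii correction. Summing over dyadic values proves iii).
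\end{proof}

\subsection{One hole}
We complexify $\cH$ and set $m_\kappa(s)=\|Q_0(e^{isz_3}e_1)\|^2$. We define $\beta_\kappa$, $\beta$ and a bilinear form $\fb$ by
\begin{equation}\label{beta}
m_\kappa(s)=m_\kappa(0)+\frac{4\pi}3\beta_\kappa(s)s^2,\quad\beta=\beta_0,\quad
\fb(v,w)=\int\beta_\kappa(|\xi|)|\xi|^2\,\hat v\cdot\overline{\hat w}\dd\xi .
\end{equation}
The classical drag of a unit ball translating in a Brinkman medium is $6\pi(1+\kappa+\kappa^2/9)$. Adding the interior energy $4\pi\kappa^2/3$ gives Brinkman's value \cite{Br}
\[
m:=m_\kappa(0)=6\pi(1+\kappa+\kappa^2/3).
\]
For $\kappa=0$ we recall Stokes' formulas, with $r=|z|\ge1$:
\begin{equation}\label{stokeslet}
Q_0e(z)=\Big(\frac3{4r}+\frac1{4r^3}\Big)e+\Big(\frac3{4r}-\frac3{4r^3}\Big)(e\cdot\hat z)\hat z,\qquad
\ip{Q_0e}v=\frac32\int_{\partial B_0}e\cdot v .
\end{equation}

\begin{lemma}\label{one}
We have $|\beta_\kappa|\lesssim1$, $|\beta_\kappa-\beta|\lesssim\kappa$ and $\beta(0)=5/2$. For $\kappa>0$ and $v,w\in\cH$,
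\begin{equation}\label{average}
\int\ip{Q_xv}w\dd x=m\int v\cdot w+\frac{4\pi}3\fb(v,w).
\end{equation}
\end{lemma}

\begin{proof}
The function $m_\kappa$ is even. By Lemma \ref{refl} i), it is $O(1+s^2)$ and its second derivative is bounded on $[-1,1]$. By iii) and polarization, $m_\kappa-m_0$ satisfies the same bounds with a factor $\kappa$. This proves the first two claims.

Let $\kappa=0$ and expand $e^{isz_3}=1+isz_3-s^2z_3^2/2+O(s^3)$. By \eqref{stokeslet}, the cross term between the first and third terms is $-2\pi s^2$. The field $z_3e_1$ is the sum of a rotation with $|\omega|^2=1/4$ and a strain with $|E|^2=1/2$. Their reflections are orthogonal, with the classical energies $8\pi|\omega|^2$ and $\frac{20\pi}3|E|^2$. The total is $\frac{10\pi}3s^2$, so $\beta(0)=5/2$.

Finally, Plancherel's theorem in $x$ gives $\int\|Q_xv\|^2\dd x=\int\|Q_0(e^{i\xi\cdot z}\hat v(\xi))\|^2\dd\xi$. Since $\hat v(\xi)\perp\xi$, invariance under $O(3)$ shows that the integrand is $m_\kappa(|\xi|)|\hat v(\xi)|^2$.
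\end{proof}

\subsection{Two holes}
Let $S=S(x,y)$ be the subset of $\{x,y\}$ prescribed by (A2) if $|x-y|<2$, and $S=\{x,y\}$ otherwise. We set
\[
P_{xy}=Q_x+Q_y-Q_xQ_y-Q_yQ_x,\qquad T_{xy}=Q_S-P_{xy}-Q_xQ_yQ_x-Q_yQ_xQ_y .
\]
Expanding the products gives
\begin{gather}
Q_xP_{xy}=Q_x-Q_xQ_yQ_x,\label{alg1}\\
T_{xy}=Q_S-2P_{xy}+P_{xy}^2-(Q_xQ_y)^2-(Q_yQ_x)^2.\label{alg2}
\end{gather}

\begin{lemma}\label{two}
Let $z=y-x$ and $M=\loc vx+\loc vy$. Uniformly in $\kappa\in[0,1]$,
\[
\|(Q_S-P_{xy})v\|\lesssim\theta(z)^2M,\qquad|\ip{T_{xy}v}v|\lesssim\theta(z)^3M^2 .
\]
If $|z|\ge20$ and $v$ equals constants $c$ on $B(x,8)$ and $c'$ on $B(y,8)$, then
\[
\tfrac12\ip{T_{xy}v}v=-m^4\,c\cdot G_\kappa(z)^3c'+O(|z|^{-4}M^2).
\]
\end{lemma}

\begin{proof}
For $|z|<4$ use Lemma \ref{refl} i). Otherwise $Z=(Q_{xy}-P_{xy})v$ is in the range of $Q_{xy}$, and \eqref{alg1} gives $Q_xZ=Q_xQ_yQ_xv$ and $Q_yZ=Q_yQ_xQ_yv$. Lemma \ref{refl} i), ii) then bound $Z$. By \eqref{alg2},
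\[
\ip{T_{xy}v}v=\|Z\|^2-2\ip{Q_xQ_yQ_xQ_yv}{Q_xv},
\]
which gives the second bound. By \eqref{repr}, $\loc{Q_yc'-mG_\kappa(z)c'}x\lesssim|z|^{-2}|c'|$. Applying this three times, together with Lemma \ref{refl} ii), we get $\loc{Q_yQ_xQ_yv-m^3G_\kappa(z)^3c'}x\lesssim|z|^{-4}M$. It remains to pair with $Q_xc$.
\end{proof}

\section{Proof of Theorem \ref{main} -- Plan of the proof}\label{sec_plan}

From now on $n$ is small and $\phi_0=4\pi n/3$. A point of $\Pi$ lies in a dimer with probability $8\phi_0+O(n^2)$, and in a larger overlapping group with probability $O(n^2)$. Thus
\begin{equation}\label{phi}
\phi=\phi_0\big(1-4(2-\sigma)\phi_0+O(n^2)\big).
\end{equation}
We let $\kappa$ be the positive root of Brinkman's relation $\kappa^2=nm$, so that
\begin{equation}\label{kappa}
\kappa^2=6\pi n\Big(1+\frac3{\sqrt2}\phi_0^{1/2}+\frac{15}4\phi_0+O(n^{3/2})\Big).
\end{equation}
Set $\bu=G_\kappa*f$ and $\ell(\psi)=\int f\cdot\psi$, so that $\ell=\ip\bu\cdot$ on $\cH$. We normalize $\|\bu\|=1$. Then $U(x)=\loc\bu x$ satisfies $n\int U^2\lesssim1$. Section \ref{sec_fin} proves the following statement, and Section \ref{sec_asy} deduces the theorem from it.

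\begin{proposition}\label{energy}
We have $\kappa\|\E|u-\bu|\|_2\lesssim n^{1/4}$ and
\[
\E\,\ell(u)=1-\phi_0\fb(\bu,\bu)-n^2\mathcal E+O(n^{7/6}),
\]
where
\[
\mathcal E=\frac{4\pi}3\int\fb(Q_x\bu,Q_x\bu)\dd x+\frac12\iint\ip{T_{xy}\bu}\bu\dd x\dd y .
\]
\end{proposition}

A random field $\psi\in L^2(\mathbb P;\cH)$ is \emph{admissible} if $\psi\in V$ almost surely. Adding $\mu u$ to \eqref{stokes} produces admissible solutions $u_\mu$ with $\|\nabla u_\mu\|_2\lesssim\|f\|_{L^{6/5}}$. They satisfy $\E\|\nabla(u_\mu-u)\|_2^2\to0$ as $\mu\to0$.

We begin with the stability estimate. The operators $D_x$ and $I_j$, the norms $\|\cdot\|_\pm$ and the term \emph{polynomial} are defined in Appendix \ref{app_poisson}.

\begin{lemma}\label{poincare}
Let $\psi$ be admissible and $\cD=\E\|\nabla\psi\|_2^2$.
\begin{itemize}
\item[i)] We have $n\|\E|\psi|\|_2^2\lesssim\cD$. For every $L^2(\R^3)^3$-valued polynomial $g$ of degree at most $4$, we have $n|\E\int g\cdot\psi|^2\lesssim\cD\,\E\|g\|_2^2$.
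\item[ii)] For every family $(\Gamma_x)$ of Hilbert-valued polynomials of degree at most $4$,
\[
\E\sum_{x\in\Pi}\|\Gamma_x(\Pi\setminus x)\|\,\loc\psi x\lesssim\Big(n\int\E\|\Gamma_x\|^2\dd x\Big)^{1/2}\cD^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Multiplying $\psi$ by the indicator of $\{\|\psi\|\le M\}$ and letting $M\to\infty$, we may assume that $\|\psi\|$ is bounded. Let $h$ be either $|\psi|$ or a component of $\psi$. Set $h^x=h(\Pi\cup x)=h+D_xh$, and write $\|\cdot\|_{-,O}$ for the norm $\|\cdot\|_-$ with values in $L^2(O)$. We claim that
\begin{equation}\label{claim}
n\|h\|_{-,\R^3}^2+n\int\|h^x\|_{-,B_x}^2\dd x\lesssim\cD .
\end{equation}

Let $d(y)=\|\nabla D_yh\|_{-,\R^3}$. By \eqref{pm}, $n\int d^2\le\cD$. Sobolev's inequality, applied to each chaos, gives $\|D_yh\|_{-,B_x}\lesssim d(y)$ for all $x$.

Fix $x$, let $W=B(x,2)$, and let $\E_W$ denote averaging over the points in $W$. Set $X=e^{n|W|}\mathbf 1_{\{\Pi\cap W=\emptyset\}}-1$. By (A1), $(1+X)h^x=0$ on $B_x$, so
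\[
\E_Wh^x=-\E_W(Xh^x)\qquad\text{on }B_x .
\]
The variable $X$ has mean zero and kernels $(-\mathbf 1_W)^{\otimes i}/i!$ for $i\ge1$. Thus $\E X_i^2=(n|W|)^i/i!$ and $\|X\|_+^2\lesssim n$. If $Y$ depends only on the points outside $W$, the products $X_iY_j$ are orthogonal and lie in the chaos of order $i+j$. Hence $\|XY\|_+\le\|X\|_+\|Y\|_+$, and by duality
\[
\|\E_Wh^x\|_{-,B_x}\lesssim\sqrt n\,\|h^x\|_{-,B_x}.
\]
Write $h=(h-\E_Wh)-\E_WD_xh+\E_Wh^x$ and use \eqref{condexp}. This gives
\[
\|h\|_{-,B_x}^2\lesssim n\int_Wd(y)^2\dd y+d(x)^2+n\|h\|_{-,B_x}^2 .
\]
We absorb the last term and integrate against $n\dd x$. This proves \eqref{claim}. Item i) follows, since $\|\E h\|_2\le\|h\|_{-,\R^3}$ and $\|g\|_+^2\le5\E\|g\|_2^2$.

For ii), let $g_x=\|\Gamma_x\|$. Since $|D_yg_x|\le\|D_y\Gamma_x\|$, \eqref{pm} gives $\|g_x\|_+^2\le5\E\|\Gamma_x\|^2$. We use
\[
\loc\psi x\lesssim\int_{B_x}|\psi|+\|\nabla\psi\|_{L^2(B(x,8))}.
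\]
By Mecke's formula, the first term contributes $n\int\E(g_x\int_{B_x}h^x)\dd x$ with $h=|\psi|$. This is controlled by duality and \eqref{claim}. For the second term, let $M_x$ be the number of points of $\Pi\setminus x$ in $B(x,16)$. Then $\sum_{x\in\Pi}(1+M_x)^{-1}\mathbf 1_{B(x,8)}\le1$. By Cauchy--Schwarz and Mecke's formula, the square of the contribution is at most $\cD\,n\int\E((1+M_x)g_x^2)\dd x$. Finally,
\[
\E(M_xg_x^2)=n\int_{B(x,16)}\E(g_x+D_yg_x)^2\dd y\lesssim\|g_x\|_+^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main} -- Computations for fixed $n$}\label{sec_fin}

We prove Proposition \ref{energy} in four steps. Recall that $\kappa^2\simeq n$, so that $n\int\theta^2\lesssim\kappa$.

\subsection*{First step: construction of an approximate solution}
We set
\[
w_j=(-1)^jI_j(Q_{x_1}\cdots Q_{x_j}\bu),\qquad w'=w_0+w_1+w_2,\qquad w=w'+w_3,
\]
with $w_0=\bu$. With $L=n^{-1/3}$, the pair correction $q$ and the corrected field $v$ are
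\[
Z_{xy}=(Q_{S(x,y)}-P_{xy})\bu,\qquad Z^L_{xy}=Z_{xy}\mathbf 1_{|x-y|<L},\qquad q=\tfrac12I_2(Z^L),\qquad v=w-q .
\]
Lemmas \ref{refl} and \ref{two} give
\begin{equation}\label{word}
\|Q_{x_1}\cdots Q_{x_j}\bu\|\lesssim U(x_j)\prod_{i=2}^j\theta(x_{i-1}-x_i),\qquad
\|Z_{xy}\|\lesssim\theta(x-y)^2\big(U(x)+U(y)\big).
\end{equation}
By \eqref{isom}, \eqref{theta} and Lemma \ref{refl} ii), we obtain for $1\le j\le3$
\begin{equation}\label{sizes}
\E\|w_j\|^2\lesssim\kappa^{j-1},\quad n\E\|w_j\|_{H^1}^2\lesssim\kappa^j,\quad
\E\|q\|^2\lesssim n,\quad n\E\|q\|_{H^1}^2\lesssim\kappa^3 .
\end{equation}

Formula \eqref{rec} shows that
\[
w=\bu-F+n\int Q_xw'\dd x,\qquad F=\sum_{x\in\Pi}Q_xw'(\Pi\setminus x).
\]
Here the sum and the integral are limits in $L^2(\mathbb P;\cH)$ of their restrictions to $|x|<R$. The limits exist because the positive operators $\int_{|x|<R}Q_x\dd x$ increase to a bounded operator. By \eqref{average} and $\kappa^2=nm$, for every $\psi\in\cH$,
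\begin{equation}\label{eqw}
\int\nabla w:\nabla\psi=\ell(\psi)-\ip F\psi+r(\psi),\qquad r(\psi)=\phi_0\fb(w',\psi)-\kappa^2\int w_3\cdot\psi .
\end{equation}

We also need bounds when some holes are prescribed. For a finite set $C$ of marked points, write $g^C=g(\Pi\cup C)$. By the freezing rule of Appendix \ref{app_poisson},
\begin{equation}\label{means}
\E(w')^{\{y\}}=(1-Q_y)\bu,\qquad\E v^{\{x,y\}}=(1-Q_{S(x,y)})\bu\quad\text{if }|x-y|<L .
\end{equation}

\begin{lemma}\label{palm}
Let $g$ be $w'$ or $v$, let $C$ have $k\ge1$ points, and let $x_0\in\R^3$. Then
\[
n\int_{\R^3}\loc{\E g^{C+h}}{x_0+h}^2\dd h\lesssim k^6,\qquad
n\int_{\R^3}\E\loc{g^{C+h}-\E g^{C+h}}{x_0+h}^2\dd h\lesssim k^6\kappa .
\]
\end{lemma}

\begin{proof}
The field $g^{C+h}$ is a sum of $O(k^3)$ multiple integrals in which some variables are frozen in $C+h$. Its mean consists of the terms with no free variable. We translate the free variables by $h$. By \eqref{word} and Lemma \ref{refl} ii), the local norm of a kernel coming from $w_j$ is bounded by a constant times $U(x_j+h)\prod_{i=1}^j\theta(x_{i-1}-x_i)$. We square and integrate first against $n\dd h$, which removes $U$. We drop the $i$-th factor when $x_i$ is frozen, and integrate the free variables from right to left. Each gives a factor $n\int\theta^2\lesssim\kappa$. The kernel of $q$ has the bound
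\[
\big(\theta(x_0-x)+\theta(x_0-y)\big)\,\theta(x-y)\,\big(U(x+h)+U(y+h)\big)
\]
and is treated in the same way.
\end{proof}

\subsection*{Second step: correction of the boundary values}
We compute $D_xw$ by the freezing rule. The terms whose first variable is frozen add up to $-Q_xw'$. Hence
\begin{equation}\label{bdry}
Q_xw^{\{x\}}=I_1(Q_xQ_yQ_x\bu)+R_x,\quad R_x=Q_xw_3-I_2(Q_xQ_yQ_xQ_{y'}\bu+Q_xQ_yQ_{y'}Q_x\bu),
\end{equation}
where the integrals are in $y,y'$. Since $\int\theta(x-y)^2\theta(y-y')^2\dd y\le\int\theta^4\lesssim1$, \eqref{word} and \eqref{sizes} give
\begin{equation}\label{Rx}
n\int\E\|R_x\|^2\dd x\lesssim\kappa^3 .
\end{equation}
By \eqref{alg1}, $Q_xv^{\{x\}}=R_x-Q_xq+I_1(Y_{xy})$, where
\[
Y_{xy}=\mathbf 1_{|x-y|<2}\,Q_x(1-Q_S)\bu+\mathbf 1_{|x-y|\ge L}\,Q_xQ_yQ_x\bu .
\]

We call \emph{clusters} the subsets of $\Pi$ corresponding to the connected components of $\bigcup_{x\in\Pi}B(x,2)$. By Cayley's formula for trees, the connected $k$-tuples with a given first point have volume at most $k^{k-2}|B(0,4)|^{k-1}$. In particular all clusters are finite for small $n$. When no other point lies in $B(x,4)$, the integral $I_1$ of the first part of $Y_{xy}$ reduces to its compensator, of norm $O(nU(x))$. Mecke's formula therefore gives
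\begin{equation}\label{singles}
\E\sum_{\text{clusters }\{x\}}\|Q_xv\|^2\lesssim\kappa^3+n^2+n/L\lesssim n^{4/3}.
\end{equation}

For a cluster $C$ we set
\[
v_C=\begin{cases}Q_xv&\text{if }C=\{x\},\\ v-(1-Q_{S(x,y)})\bu&\text{if }C=\{x,y\},\\ v&\text{if }\#C\ge3,\end{cases}
\qquad\zeta=\sum_C\mathcal L_Cv_C,\qquad\tilde v=v-\zeta .
\]
The terms of $\zeta$ have disjoint supports, and we bound them by Lemma \ref{lift}. For singletons we use \eqref{singles}. For the other clusters we use Mecke's formula, \eqref{means} and Lemma \ref{palm}, covering a ball of radius $4k$ by $O(k^3)$ balls of radius $8$. This yields, with an absolute constant $K$,
\begin{equation}\label{zeta}
\E\|\zeta\|^2\lesssim n^{4/3}+n\kappa+\sum_{k\ge3}k^{13}(Kn)^{k-1}\lesssim n^{4/3}.
\end{equation}
By construction, $\tilde v=(1-Q_{S(x,y)})\bu$ on both balls of a cluster $\{x,y\}$, and $\tilde v=0$ on all other balls $B_x$, $x\in\Pi$. By (A1) and (A2), $\tilde v$ is admissible.

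\subsection*{Third step: control of the error in the equation}
Let $\psi$ be admissible and $\cD=\E\|\nabla\psi\|_2^2$. We prove that
\begin{equation}\label{resid}
\Big|\E\int\nabla\tilde v:\nabla\psi-\E\,\ell(\psi)\Big|\lesssim n^{2/3}\cD^{1/2}.
\end{equation}
Using \eqref{rec} twice, we write $q=q^\circ-q'$ with
\[
q^\circ=\sum_{\{x,y\}\subset\Pi}Z^L_{xy},\qquad q'=I_1\Big(n\int Z^L_{xy}\dd y\Big)+\frac{n^2}2\iint Z^L_{xy}\dd x\dd y .
\]
Since $n\int_{|z|<L}\theta^2\lesssim nL$, the first term of $q'$ has second moment $O((nL)^2)$. For $g\in\cH$,
\[
n^2\iint|\ip{Z^L_{xy}}g|\lesssim n^2\iint_{|x-y|<L}\theta(x-y)^2\big(U(x)+U(y)\big)\big(\loc gx+\loc gy\big)\lesssim nL\|g\| .
\]
Thus $\E\|q'\|^2\lesssim n^{4/3}$. The same bounds show that $q'$ and $q^\circ$ are the limits in $L^2(\mathbb P;\cH)$ of their restrictions to $|x|,|y|<R$. By \eqref{eqw}, the quantity to be estimated in \eqref{resid} is
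\[
-\E\ip{F+q^\circ}\psi+\E\Big(\ip{q'}\psi+r(\psi)+\kappa^2\int q\cdot\psi-\int\nabla\zeta:\nabla\psi\Big).
\]
The second expectation is $O(n^{2/3}\cD^{1/2})$ by Lemma \ref{poincare} i), \eqref{sizes} and \eqref{zeta}.

The series for $\ip{F+q^\circ}\psi$ converges absolutely in $L^1(\mathbb P)$, by Lemma \ref{poincare} ii) applied to $Q_xw'$ and to $\sum_y\|Z^L_{xy}\|$. We may therefore regroup its terms. Let $N_x$ be the number of points of $\Pi\setminus x$ in $B(x,4)$, and define
\begin{gather*}
\Gamma^1_x=\sum_{y\in\Pi,\ |y-x|<2}Q_x\big(w'-(1-Q_y)\bu\big),\qquad\Gamma^2_x=N_x(N_x-1)Q_xw',\\
\Gamma^3_x=\sum_{y\ne y'\in\Pi}\|Z^L_{xy}\|\,\mathbf 1_{|y'-x|<4}.
\end{gather*}
There are four kinds of terms. In this list the $\Gamma^i_x$ are evaluated at $\Pi\setminus x$.
\begin{itemize}
\item Terms whose indices overlap no other point vanish, by (A1).
\item For a dimer $\{x,y\}$ we have $Q_S\psi=0$. Since $P_{xy}=Q_x(1-Q_y)+Q_y(1-Q_x)$, the terms with indices $x$, $y$ and $\{x,y\}$ add up to $\ip{\Gamma^1_x+\Gamma^1_y}\psi$.
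\item If $x$ overlaps a point and is not in a dimer, then $N_x\ge2$. The term of $F$ with index $x$ is then $O(\|\Gamma^2_x\|\loc\psi x)$.
\item For each remaining pair, Lemma \ref{refl} i) bounds $\|Q_{xy}\psi\|$ by the local norms of $\psi$ at those of $x,y$ that overlap some point. If $x$ is one of them, then $B(x,4)$ contains a point $y'\notin\{x,y\}$, because $\{x,y\}$ is not a dimer. These terms add up to $O(\sum_x\Gamma^3_x\loc\psi x)$.
\end{itemize}
We apply \eqref{sum} once to $\Gamma^1_x$ and twice to $\Gamma^2_x$ and $\Gamma^3_x$, noting that $nL^3=1$. All three are polynomials of degree at most $4$. By \eqref{means}, Lemma \ref{palm} and \eqref{word},
\[
n\int\E\|\Gamma^1_x\|^2\dd x\lesssim n\kappa,\qquad n\int\E\big(\|\Gamma^2_x\|^2+|\Gamma^3_x|^2\big)\dd x\lesssim n^2 .
\]
Lemma \ref{poincare} ii) completes the proof of \eqref{resid}.

Taking $\psi=u_\mu-\tilde v$ in \eqref{resid} and letting $\mu\to0$, we obtain
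\begin{equation}\label{close}
\E\|\nabla(u-\tilde v)\|_2^2\lesssim n^{4/3}.
\end{equation}
Lemma \ref{poincare} i) and Fatou's lemma give $\kappa\|\E|u-\tilde v|\|_2\lesssim n^{2/3}$. Also $\kappa^2\E\|\tilde v-\bu\|_2^2\lesssim\kappa$ by \eqref{sizes} and \eqref{zeta}. This proves the first assertion of Proposition \ref{energy}.

\subsection*{Fourth step: computation of the energy}
The weak formulation gives
\[
\ell(u)=2\ell(\tilde v)-\|\nabla\tilde v\|_2^2+\|\nabla(u-\tilde v)\|_2^2 .
\]
We insert $\tilde v=w-(q+\zeta)$ and use \eqref{eqw} with $\psi=w$ and $\psi=q+\zeta$. Since $\E\,\ell(w)=1$, we get from \eqref{close}
\begin{equation}\label{split}
\E\,\ell(u)=1+\E\Big(-r(w)+2r(q+\zeta)-\ip Fw+2\ip F{\tilde v}-\|\nabla(q+\zeta)\|_2^2\Big)+O(n^{4/3}).
\end{equation}
Orthogonality of the chaoses, \eqref{sizes} and \eqref{zeta} give
\begin{gather*}
\E\,r(w)=\phi_0\fb(\bu,\bu)+\phi_0n\int\fb(Q_x\bu,Q_x\bu)\dd x+O(n^{3/2}),\qquad\E\,r(q+\zeta)=O(n^{5/4}),\\
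\E\|\nabla(q+\zeta)\|_2^2=\frac{n^2}2\iint\|Z_{xy}\|^2+O(n^{7/6}).
\end{gather*}
Next, $R_x$ is orthogonal to the chaoses of orders $0$ and $1$. By Mecke's formula, \eqref{bdry}, \eqref{Rx} and the bound \eqref{sizes} on $w_2$,
\[
\E\ip Fw=n\int\E\ip{Q_xw'}{Q_xw^{\{x\}}}\dd x=-n^2\iint\ip{(Q_yQ_x)^2\bu}\bu+O(n^{5/4}).
\]
Finally, the values of $\tilde v$ on the balls show that
\[
\ip F{\tilde v}=\sum_{\text{clusters }\{x,y\}}\big\langle Q_xw'(\Pi\setminus x)+Q_yw'(\Pi\setminus y),\,(1-Q_S)\bu\big\rangle .
\]
The terms with $|x-y|\ge2$ vanish. We apply Mecke's formula and replace $(w')^{\{y\}}$ and $(w')^{\{x\}}$ by their means \eqref{means}. This costs $O(n\kappa^{1/2})$ by Lemma \ref{palm}. We then drop the condition that no third point be near, which costs $O(n^2)$. Hence
\[
\E\ip F{\tilde v}=\frac{n^2}2\iint\ip{P_{xy}\bu}{(1-Q_S)\bu}+O(n^{5/4}).
\]
We substitute these five expressions into \eqref{split} and observe that
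\[
\|Z_{xy}\|^2-2\ip{P_{xy}\bu}{(1-Q_S)\bu}=\ip{(Q_S-2P_{xy}+P_{xy}^2)\bu}\bu .
\]
Identity \eqref{alg2} then yields Proposition \ref{energy}.\qed

\section{Proof of Theorem \ref{main} -- Asymptotics $n\to0$}\label{sec_asy}

We define
\begin{equation}\label{eta}
\eta(s)=\frac3{4\pi}\int_{\R^3}e_1\cdot\big(6\pi G_1(z)\big)^3e_1\,(1-\cos sz_3)\dd z .
\end{equation}
Since $|z|^2|G_1|^3$ is integrable, $|\eta(s)|+|s\eta'(s)|\lesssim s^2$. For holes centered at $0$ and $z$, with $S=S(0,z)$, we set
\[
j_\kappa(z)=\frac13\sum_{i=1}^3\Big(\frac12\|Q_Se_i\|^2-m+\ip{Q_0e_i}{Q_ze_i}-m|Q_0e_i(z)|^2\Big).
\]
This does not depend on the marks. By the symmetry exchanging the two holes,
\begin{equation}\label{jsplit}
j_\kappa(z)=\frac13\sum_{i=1}^3\Big(\frac12\ip{T_{0z}e_i}{e_i}+\big[\|Q_zQ_0e_i\|^2-m|Q_0e_i(z)|^2\big]\Big).
\end{equation}

\begin{lemma}\label{mult}
With $J=\int j_\kappa(z)\dd z$, we have
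\[
\mathcal E=\int\Big(J+\frac{4\pi}3\frac{m^4}{(6\pi)^3}\,\eta(|\xi|/\kappa)\Big)|\widehat{\bu}(\xi)|^2\dd\xi+O(\kappa^{-1}|\log\kappa|).
\]
\end{lemma}

\begin{proof}
Let $c_x$ be the mean of $\bu$ on $B(x,8)$. As functions of $x$, $U(x)$ has $L^2$ norm $O(\kappa^{-1})$, while $\loc{\bu-c_x}x$ and $c_x-\bu(x)$ have $L^2$ norm $O(1)$. The $L^2$ norm of $c_x-c_{x+z}$ is at most $\min(|z|,2/\kappa)$.

In the first term of $\mathcal E$ we replace $\bu$ by $c_x$, at a cost $O(\kappa^{-1})$. For the second term, put $z=y-x$ and consider the quadratic form
\[
\mathcal R_{xy}(\bu)=\tfrac12\ip{T_{xy}\bu}\bu+\mathbf 1_{|z|>2}\,m^4c_x\cdot G_\kappa(z)^3c_y .
\]
Its value differs from its value on the constant field $c_x$ by at most a constant times
\[
\big(U(x)+U(y)\big)\Big(\theta(z)^3\big(\loc{\bu-c_x}x+\loc{\bu-c_y}y\big)+(1+|z|)^{-4}|c_x-c_y|\Big).
\]
For $|z|<20$ this follows from the boundedness of the form. For $|z|\ge20$, first replace $\bu$ by $c_x$ near $x$ and by $c_y$ near $y$, and then use the last assertion of Lemma \ref{two}. The integral of this error is $O(\kappa^{-1}|\log\kappa|)$.

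By \eqref{average}, the square bracket in \eqref{jsplit} has integral $\frac{4\pi}3\fb(Q_0e_i,Q_0e_i)$. Using rotation invariance we arrive at
\[
\mathcal E=J\int|c_x|^2\dd x+m^4\iint_{|z|>2}c_x\cdot G_\kappa(z)^3(c_x-c_{x+z})\dd x\dd z+O(\kappa^{-1}|\log\kappa|).
\]
Since $|J|\lesssim|\log\kappa|$, we may replace $c$ by $\bu$ within the same error. We then apply Plancherel's theorem. Restoring the region $|z|<2$ changes the multiplier by $O(|\xi|^2)$, hence $\mathcal E$ by $O(1)$. The multiplier is scalar on $\xi^\perp$, and the scaling $G_\kappa(z)=\kappa G_1(\kappa z)$ gives the result.
\end{proof}

To compute $J$ we introduce the mean Stokes drag per ball of a pair,
\[
\lambda(r)=\frac1{36\pi}\sum_{i=1}^3\|Q_{0z}e_i\|^2\qquad(\kappa=0,\ |z|=r).
\]
For $r<2$ we set $\lambda_\sigma=\lambda$ if $\sigma=2$, and $\lambda_\sigma=\sigma/2$ otherwise. For $r\ge2$ we set $\lambda_\sigma=\lambda$. The formula for $G_\kappa$ gives
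\[
\tfrac13\operatorname{tr}\big(6\pi G_\kappa(z)\big)^3=\frac{\tau(\kappa|z|)}{|z|^3},\qquad
\tau(s)=9\gamma(s)^3+\tfrac94\big(e^{-s}-\gamma(s)\big)^3,\qquad\tau(0)=\tfrac{45}{32}.
\]
The constants in \eqref{alpha} are
\begin{equation}\label{const}
\begin{aligned}
c_0=c_1&=5+3\int_2^\infty\Big(\lambda(r)-1+\frac1r-\frac9{8r^2}+\frac{45}{32r^3}\Big)r^2\dd r+3\int_0^\infty\tau'(s)\log\frac s{3\sqrt2}\dd s,\\
c_2&=c_0+3\int_0^2(\lambda(r)-1)\,r^2\dd r .
\end{aligned}
\end{equation}

\begin{lemma}\label{J}
These integrals converge, and $\kappa^2+n^2J=\alpha^2(1+O(n^{17/16}))$.
\end{lemma}

\begin{proof}
For $\kappa\in[0,1]$ let $\rho_\kappa(z)=j_\kappa(z)+\mathbf 1_{|z|>2}\frac{m^4}3\operatorname{tr}G_\kappa(z)^3$. We claim that $|\rho_\kappa(z)|\lesssim|z|^{-4}$ for $|z|\ge20$. By Lemma \ref{two}, it suffices to bound the square bracket in \eqref{jsplit}. By \eqref{repr}, $|\nabla^kQ_0e_i|\lesssim|z|^{-1-k}$ on $B(z,8)$ for $k\le2$. We Taylor expand $Q_0e_i$ at $z$. The constant term cancels $m|Q_0e_i(z)|^2$. The reflections of the constant and linear terms are orthogonal by parity. The remaining terms are $O(|z|^{-4})$, as claimed.

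Lemma \ref{refl} iii) and the identity $\ip{Q_0e_i}{Q_ze_i}=\ip{Q_zQ_0e_i}{Q_ze_i}$ give $\int_{|z|<R}|\rho_\kappa-\rho_0|\lesssim\kappa^{1/2}R^3$ for $R\ge1$. Choosing $R=\kappa^{-1/8}$, we obtain
\begin{equation}\label{Jlim}
\frac{nJ}{6\pi}=3\phi_0\Big(\int_0^\infty\frac{\rho_0(r)}{6\pi}r^2\dd r-\int_{2\kappa}^\infty\tau(s)\frac{{\rm d}s}s+O(\kappa^{1/8})\Big).
\end{equation}
By \eqref{stokeslet}, $j_0/6\pi=\lambda_\sigma-1+A-B$, where
\[
A(r)=\begin{cases}1-r/4,&r\le2,\\1/r,&r>2,\end{cases}\qquad
B(r)=\begin{cases}1,&r\le1,\\ \frac9{8r^2}-\frac1{4r^4}+\frac1{8r^6},&r>1.\end{cases}
\]
Here $A$ is the mean of $1/\max(1,|\cdot|)$ over $\partial B_z$. We have
\[
\int_0^2A\,r^2\dd r=\frac53,\qquad\int_0^\infty\Big(B-\frac9{8r^2}\mathbf 1_{r>2}\Big)r^2\dd r=\frac54 .
\]
The integrability of $\rho_0$ thus gives that of the first integrand in \eqref{const}. Since $2\kappa=3\sqrt2\,\phi_0^{1/2}(1+O(\kappa))$, an integration by parts yields
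\[
-\int_{2\kappa}^\infty\tau(s)\frac{{\rm d}s}s=\frac{45}{64}\log\phi_0+\int_0^\infty\tau'(s)\log\frac s{3\sqrt2}\dd s+O(\kappa).
\]
We combine this with \eqref{Jlim} and \eqref{kappa}, noting that $\frac{15}4+3(\frac53-\frac54)=5$:
\[
\frac{\kappa^2+n^2J}{6\pi n}=1+\frac3{\sqrt2}\phi_0^{1/2}+\frac{135}{64}\phi_0\log\phi_0+\Big(c_0+3\int_0^2(\lambda_\sigma-1)r^2\dd r\Big)\phi_0+O(n^{17/16}).
\]
For $\sigma\le1$ we have $3\int_0^2(\lambda_\sigma-1)r^2\dd r=-4(2-\sigma)$. Since $6\pi n=9\phi_0/2$, the lemma follows from \eqref{phi} in all three cases.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $\cS_0=|\xi|^2+\kappa^2$, so that $|\cS-\cS_0|\lesssim n|\log n|\,\cS_0$. Proposition \ref{energy}, Lemmas \ref{one}, \ref{mult}, \ref{J} and the bounds on $\eta$ give
\[
\E\,\ell(u)=\int(2\cS_0-\cS)|\widehat{\bu}|^2\dd\xi+O(n^{17/16})=\int\frac{\cS_0^2}{\cS}|\widehat{\bu}|^2\dd\xi+O(n^{17/16}).
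\]
The last integral is $\ell(u_*)$. Removing the normalization, we have shown that
\[
\Big|\int f\cdot(\E u-u_*)\Big|\lesssim n^{17/16}\|G_\kappa*f\|^2 .
\]
The maps $f\mapsto\E u$ and $f\mapsto u_*$ are linear and symmetric. By polarization,
\[
\Big|\int g\cdot(\E u-u_*)\Big|\lesssim n^{17/16}\|G_\kappa*f\|\,\|G_\kappa*g\|\qquad\text{for all }g\in C_c^\infty(\R^3)^3 .
\]
Since $\|G_\kappa*g\|\le\kappa^{-1}\|g\|_2$, the field $\E u-u_*$ is in $L^2$, hence in $\cH$. The fields $G_\kappa*g$ are dense in $\cH$, so $\|\E u-u_*\|\lesssim n^{17/16}\|\bu\|$. Finally $\alpha\simeq\kappa$, $\phi\simeq n$ and $\|u_*-\bu\|\lesssim n|\log n|\,\|\bu\|$. This gives the first estimate of the theorem, and Proposition \ref{energy} gives the second.\qed

\section{Consequences and remarks}\label{sec_rem}

\subsection{On Brinkman's and Darcy's laws}
We prove Corollary \ref{cor}. Since $|\beta|\lesssim1$ and $|\eta(s)|\lesssim s^2$, we have $\cS=(|\xi|^2+\alpha^2)(1+O(\phi))$. This gives i). It also gives $\alpha\|u_*\|_\alpha\lesssim\|f^{\rm sol}\|_2$. As $a\to0$ at fixed $\phi$, the ratio $\alpha^2/\cS(\xi)$ stays bounded and tends to $1$ for each $\xi$. Thus $\alpha^2u_*\to f^{\rm sol}$ in $L^2$, and ii) follows.

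For iii) we first check the behavior of $\eta$. The kernel in \eqref{eta} is integrable at infinity. Near $0$ it equals $|z|^{-3}\Omega(\hat z)+O(|z|^{-2})$, where $\Omega$ is smooth with mean $45/32$. Since $\int_{\mathbb S^2}\Omega(\omega)\cos(t\omega_3)\dd\omega=O(1/t)$, we get $\eta(s)=\frac{135}{32}\log s+O(1)$ as $s\to\infty$. In particular there is $s_1$ with $\eta(s_1)\ne s_1^2\eta(1)$.

Suppose that $\|\E u-u_{\mu,\nu}\|_\alpha\le\delta\phi\|u_*\|_\alpha$ for all $f$, with $\delta\le1$. Theorem \ref{main} then implies
\[
\Big|\frac{\cS(\xi)}{\mu|\xi|^2+\nu}-1\Big|\le\delta\phi+C\phi^{17/16}\qquad\text{for all }\xi .
\]
At $|\xi|=s\alpha$ with $s$ fixed, we have $\cS/\alpha^2=1+(1+\frac52\phi)s^2+\phi\eta(s)+o(\phi)$. The functional $h\mapsto h(s_1)-s_1^2h(1)+(s_1^2-1)h(0)$ vanishes on affine functions of $s^2$. Applying it gives $|\eta(s_1)-s_1^2\eta(1)|\lesssim\delta+o(1)$. Hence $\delta$ is bounded below for small $\phi$, which proves iii).\qed

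\subsection{On the fourth coefficient}
The first three terms of \eqref{alpha} are exactly those of \cite{Ch,Ho,Hin}. For the fourth, a rough evaluation of \eqref{const} with the two-sphere series of \cite{JO} gives $c_0\approx5+3.27+11.99\approx20.3$. The value usually quoted for disjoint spheres is $16.456$ \cite{KR}, which is close to $c_0$ minus the contribution $15/4$ of \eqref{kappa}. We have not determined the origin of this difference. The numerical evaluation is not rigorous and is not used in any proof.

\appendix

\section{A lifting lemma}

\begin{lemma}\label{lift}
Let $C$ be a set of $k$ centers such that $O=\bigcup_{x\in C}B(x,2)$ is connected, and let $x_0\in C$. There is a linear map $\mathcal L_C$ from divergence-free fields $v\in H^1(B(x_0,4k))$ to $\cH$ such that $\mathcal L_Cv$ is supported in $O$, equals $v$ on $\bigcup_{x\in C}B_x$, and satisfies
\[
\|\mathcal L_Cv\|_{H^1}\lesssim k^2\|v\|_{H^1(B(x_0,4k))}.
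\]
\end{lemma}

\begin{proof}
We have $O\subset B(x_0,4k)$. A divergence-free $H^1$ field on the unit ball has an $H^2$ vector potential that depends linearly and boundedly on it \cite[Section I.3]{GR}. By scaling, $v=\operatorname{curl}A$ on $B(x_0,4k)$ with $\|A\|_{H^2}\lesssim k^2\|v\|_{H^1}$. Let $\chi$ be the indicator of $\bigcup_{x\in C}B(x,3/2)$ mollified at scale $1/4$. Then $\mathcal L_Cv=\operatorname{curl}(\chi A)$ has the required properties.
\end{proof}

For a cluster of $\Pi$ we take as $x_0$ the point with the smallest mark.

\section{Reminders on Poisson processes}\label{app_poisson}

The following standard facts can be found in, or read off directly from, \cite[Chapters 4, 12, 18]{LP} and \cite{La}. They extend coordinatewise to variables with values in a separable Hilbert space. We write $D_xF=F(\Pi\cup x)-F(\Pi)$. \emph{Mecke's formula} states that, for nonnegative or integrable $H$,
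\[
\E\sum_{\substack{x_1,\dots,x_k\in\Pi\\\text{distinct}}}H(x_1,\dots,x_k,\Pi\setminus\{x_1,\dots,x_k\})=n^k\int\E H(x_1,\dots,x_k,\Pi)\dd x_1\cdots{\rm d}x_k .
\]

The Wiener--It\^o integral $I_j(g)$ is the integral of $g$, off the diagonals, against the $j$-th power of $\Pi-n\dd x$. It depends only on the symmetrization of $g$. Integrals of different orders are orthogonal, and
\begin{equation}\label{isom}
\E\|I_j(g)\|^2\le j!\,n^j\int\|g\|^2,
\end{equation}
with equality for symmetric $g$. Every $F\in L^2(\mathbb P)$ is the sum of its chaoses $F_j=I_j(g_j)$, where $g_j=\frac1{j!}\E D_{x_1}\cdots D_{x_j}F$. We call $F$ a \emph{polynomial of degree at most $k$} if $F_j=0$ for $j>k$. The \emph{freezing rule} states that $I_j(g)(\Pi\cup C)$ is the sum, over all ways of assigning distinct points of $C$ to some of the variables (possibly none), of the multiple integrals in the remaining variables.

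If $H_x=I_j(g(x,\cdot))$ vanishes for $x$ outside a bounded set, then
\begin{equation}\label{rec}
\sum_{x\in\Pi}H_x(\Pi\setminus x)=I_{j+1}(g)+n\int H_x\dd x .
\end{equation}
Suppose that the $H_x$ are polynomials of degree at most $j\le3$ that vanish outside a bounded set $W$ with $n|W|\lesssim1$. Then the sum has degree at most $j+1$, and \eqref{rec}, \eqref{isom} and Cauchy--Schwarz give
\begin{equation}\label{sum}
\E\Big\|\sum_{x\in\Pi}H_x(\Pi\setminus x)\Big\|^2\lesssim n\int\E\|H_x\|^2\dd x .
\end{equation}

We use the mutually dual norms $\|F\|_\pm^2=\sum_j(j+1)^{\pm1}\E\|F_j\|^2$. The variable $D_xF_j$ lies in the chaos of order $j-1$, and $n\int\E\|D_xF_j\|^2\dd x=j\,\E\|F_j\|^2$. Consequently,
\begin{equation}\label{pm}
\|F\|_+^2=\E\|F\|^2+n\int\E\|D_xF\|^2\dd x,\qquad n\int\|D_xF\|_-^2\dd x\le\E\|F\|^2 .
\end{equation}
We use the second relation only for bounded $F$. Finally, averaging over the points in a set $W$ multiplies each kernel by the indicator that all its variables lie outside $W$. This operation $\E_W$ is therefore a contraction for both norms, and for bounded $F$,
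\begin{equation}\label{condexp}
\|F-\E_WF\|_-^2\le n\int_W\|D_yF\|_-^2\dd y .
\end{equation}

\begin{thebibliography}{99}
\bibitem{Al} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, II, \emph{Arch. Ration. Mech. Anal.} 113 (1991).
\bibitem{BK} A. Yu. Beliaev, S. M. Kozlov, Darcy equation for random porous media, \emph{Comm. Pure Appl. Math.} 49 (1996).
\bibitem{Br} H. C. Brinkman, A calculation of the viscous force exerted by a flowing fluid on a dense swarm of particles, \emph{Appl. Sci. Res.} A1 (1947).
\bibitem{CH} K. Carrapatoso, M. Hillairet, On the derivation of a Stokes--Brinkman problem from Stokes equations around a random array of moving spheres, \emph{Comm. Math. Phys.} 373 (2020).
\bibitem{Ch} S. Childress, Viscous flow past a random array of spheres, \emph{J. Chem. Phys.} 56 (1972).
\bibitem{DGR} L. Desvillettes, F. Golse, V. Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, \emph{J. Stat. Phys.} 131 (2008).
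\bibitem{DG1} M. Duerinckx, A. Gloria, On Einstein's effective viscosity formula, arXiv:2008.03837.
\bibitem{DG2} M. Duerinckx, A. Gloria, Batchelor's formula and infrared renormalization for sedimentation, arXiv:2607.09995.
\bibitem{FOT} R. Figari, E. Orlandi, S. Teta, The Laplacian in regions with many small obstacles: fluctuations around the limit operator, \emph{J. Stat. Phys.} 41 (1985).
\bibitem{GVH} D. G\'erard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula, \emph{Arch. Ration. Mech. Anal.} 238 (2020).
\bibitem{GR} V. Girault, P.-A. Raviart, \emph{Finite Element Methods for Navier--Stokes Equations}, Springer, 1986.
\bibitem{Gi} A. Giunti, Derivation of Darcy's law in randomly perforated domains, \emph{Calc. Var. Partial Differential Equations} 60 (2021).
\bibitem{GH} A. Giunti, R. M. H\"ofer, Homogenisation for the Stokes equations in randomly perforated domains under almost minimal assumptions on the size of the holes, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019).
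\bibitem{Ha} H. Hasimoto, On the periodic fundamental solutions of the Stokes equations and their application to viscous flow past a cubic array of spheres, \emph{J. Fluid Mech.} 5 (1959).
\bibitem{Hil} M. Hillairet, On the homogenization of the Stokes problem in a perforated domain, \emph{Arch. Ration. Mech. Anal.} 230 (2018).
\bibitem{Hin} E. J. Hinch, An averaged-equation approach to particle interactions in a fluid suspension, \emph{J. Fluid Mech.} 83 (1977).
\bibitem{HJ} R. M. H\"ofer, J. Jansen, Convergence rates and fluctuations for the Stokes--Brinkman equations as homogenization limit in perforated domains, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{HV} R. M. H\"ofer, J. J. L. Vel\'azquez, The method of reflections, homogenization and screening for Poisson and Stokes equations in perforated domains, \emph{Arch. Ration. Mech. Anal.} 227 (2018).
\bibitem{Ho} I. D. Howells, Drag due to the motion of a Newtonian fluid through a sparse random array of small fixed rigid objects, \emph{J. Fluid Mech.} 64 (1974).
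\bibitem{JO} D. J. Jeffrey, Y. Onishi, Calculation of the resistance and mobility functions for two unequal rigid spheres in low-Reynolds-number flow, \emph{J. Fluid Mech.} 139 (1984).
\bibitem{KR} S. Kim, W. B. Russel, Modelling of porous media by renormalization of the Stokes equations, \emph{J. Fluid Mech.} 154 (1985).
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, \emph{Comm. Math. Phys.} 244 (2004).
\bibitem{La} G. Last, Stochastic analysis for Poisson processes, in \emph{Stochastic Analysis for Poisson Point Processes}, Springer, 2016.
\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{Ru} J. Rubinstein, On the macroscopic description of slow viscous flow past a random array of spheres, \emph{J. Stat. Phys.} 44 (1986).
\bibitem{RT} J. Rubinstein, S. Torquato, Flow in random porous media: mathematical formulation, variational principles, and rigorous bounds, \emph{J. Fluid Mech.} 206 (1989).
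\end{thebibliography}
\end{document}
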